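\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined,noend]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\dt}{\tilde{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Split}{\textsc{Split}}

\title{An $O(\mathrm{OPT}^3)$-Distortion Tree Embedding\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A weighted tree is one of the simplest summaries of the pairwise distances of a data set. If the tree must be an ultrametric, the fit of minimum distortion can be approximated in subquadratic time on Euclidean data (Bathie and Lagarde, 2025). For unrestricted trees, no subquadratic algorithm was known to keep the distortion bounded whenever the optimal distortion $\opt$ is bounded. Even in polynomial time, the best published bound is $(\opt\cdot\log n)^{O(\sqrt{\log\Delta})}$, where $\Delta$ is the spread of the input (B\u{a}doiu, Indyk and Sidiropoulos, 2007).

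We give an algorithm that, for $n$ points in $\R^k$ and any fixed $\epsilon>0$, finds a tree of distortion $O(\opt^3)$ in time $\Ot(kn^{1+\epsilon})$. The distortion does not depend on the number of points, the dimension or the spread. The same bound is reached in time $\Ot(n)$ in fixed dimension, in time $\Ot(mn^{\epsilon})$ for the metric of a weighted graph with $m$ edges, and in time $\Ot(n^2)$ for an arbitrary metric. As a consequence, the minimum dilation tree of a Euclidean point set can be approximated within $O(n^{2/3})$ in almost-linear time.
\end{abstract}

\section{Introduction}\label{sec:intro}

Hierarchical clustering and phylogenetic reconstruction both start from pairwise distances and look for a tree that explains them. The tree replaces a quadratic table by an object of linear size that can be drawn, searched and cut into clusters. On large data sets the table is too big to write down, so the tree has to be found after computing only a small fraction of the distances.

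This goal has been reached for \emph{ultrametrics}, the trees whose leaves all lie at the same depth. Farach, Kannan and Warnow~\cite{FKW95} compute the ultrametric of minimum distortion in quadratic time. For Euclidean inputs, \cite{CKL20} and \cite{CDL21} gave subquadratic constant-factor approximations, and Bathie and Lagarde~\cite{BL25} obtained a $c$-approximation in time about $n^{1+1/c}$ for every $c>1$.

Equal depth is a strong assumption, however. In phylogenetics it says that all lineages evolve at the same rate, and in data analysis it rules out every elongated shape. Equally spaced points on a line form a tree exactly, yet every ultrametric distorts them by a factor of at least $n-1$.

In this paper we drop the assumption and keep the objective. In the \emph{best tree fit} problem we are given a metric space $(X,d)$, and we look for a weighted tree $T$ containing $X$ such that $d\le d_T\le c\cdot d$ on $X$, with $c$ as small as possible. We write $\opt$ for the least such $c$. B\u{a}doiu, Indyk and Sidiropoulos~\cite{BIS07} gave a polynomial-time algorithm with distortion $(\opt\cdot\log n)^{O(\sqrt{\log\Delta})}$, where $\Delta$ is the ratio of the largest distance to the smallest. This bound grows with $n$ and $\Delta$ even when $\opt=2$.

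\subsection{Our contribution}

We ask whether \textbf{data that is close to a tree can be fitted by a tree in subquadratic time}, with a distortion that depends only on how close it is. We show that almost-linear time is enough.

\begin{theorem}\label{thm:main}
Let $(X,d)$ be an $n$-point metric space and fix $\epsilon\in(0,1]$. A non-contracting tree with vertex set $X$ and distortion $O(\min\{\opt^3,n\})$ can be computed
\begin{enumerate}
\item[(i)] in time $\Ot(kn^{1+\epsilon})$, with high probability, if $X$ is a subset of Euclidean space $\R^k$;
\item[(ii)] deterministically in time $\Ot(n)$, if $X\subseteq\R^k$ and $k$ is fixed;
\item[(iii)] in time $\Ot(mn^{\epsilon})$, with high probability, if $d$ is the shortest-path metric of a given weighted graph with $m$ edges;
\item[(iv)] deterministically in time $\Ot(n^2)$, if $d$ is given as a matrix.
\end{enumerate}
The constant in the distortion is $O(\epsilon^{-3/2})$ in (i), $O(k^{3/2})$ in (ii), $O(\epsilon^{-6})$ in (iii), and absolute in (iv). In (i), (ii) and (iv), each edge $xy$ of the tree has length $d(x,y)$.
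\end{theorem}

Here $\Ot$ hides factors polynomial in $\log(n\Delta)$. The optimum may use vertices outside $X$, while our tree uses none. For a spanning tree of a point set, distortion is usually called \emph{dilation}. Since $\min\{\opt^3,n\}\le n^{2/3}\opt$, we also get the following.

\begin{corollary}\label{cor:dilation}
The minimum dilation spanning tree of $n$ points in $\R^k$ can be approximated within a factor $O(n^{2/3})$, in the time bounds (i) and (ii).
\end{corollary}

The algorithm has two main components:
\begin{itemize}
\item A recursive decomposition in which each new cluster is entered through a \emph{gate}. This is a point that provably lies close to the place where an optimal tree enters the cluster, and it is found without knowing that tree.
\item Two procedures that together find all gates in almost-linear time, although the recursion may have depth $\Omega(n)$.
\end{itemize}

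Our guarantee is a power of $\opt$ and not a constant multiple of it, and we do not claim that the exponent $3$ is best possible. As for the running time, removing the factor $n^\epsilon$ from (i) would require progress on closest pair problems. Suppose that one pair is at distance $\delta<1$ and all other distances lie in $[1,2]$. Then $\opt\le3$, and the special pair is the closest pair of every tree of distortion less than $1/\delta$. For constant $\delta$, no algorithm is known to find such a pair in time $n^{1+o(1)}$ in high dimension.

\subsection{Related work}

For \emph{additive} error, Agarwala et al.~\cite{ABFPT99} approximate the best tree within a factor $3$ in the maximum norm, and Cohen-Addad et al.~\cite{CDKPT21} within a constant factor in the $\ell_1$ norm. Both reduce the problem to ultrametric fitting. The reduction shifts the distances additively and does not preserve distortion.

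For distortion, the closest earlier work is \cite{BIS07}. Constant factors are known for the metrics of \emph{unweighted} graphs \cite{BIS07}, and Chepoi et al.~\cite{CDNRV10} obtain the factor $6$ in time $O(mn)$. These algorithms use the layering partition~\cite{CD00}, which removes a growing ball and splits the rest into connected components. Our decomposition descends from this idea. It differs in that edges of all scales are present at once and the center of the ball moves.

Eppstein~\cite{Eppstein00} asked for an approximation algorithm for the minimum dilation tree, and observed that a minimum spanning tree has dilation $O(n)$. The exact problem is NP-hard~\cite{CHL08}. De Berg et al.~\cite{BCKNW26} recently obtained the first sublinear ratio, $\Ot(n^{14/15})$, for points in the plane.

Another line of work bounds the worst case over all inputs. A single tree needs distortion $\Omega(n)$ on a cycle~\cite{RR98}, while a random tree has expected stretch $O(\log n)$ on each pair~\cite{FRT04}. These results give no better bound when the input is close to a tree.

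We use several standard tools: sparse covers~\cite{AP90}, locality-sensitive hashing~\cite{AI06}, the star spanners of Har-Peled, Indyk and Sidiropoulos~\cite{HIS13}, exponential shifts~\cite{MPX13} and dynamic connectivity~\cite{HLT01}. As in the cut weight algorithm of \cite{BL25}, we charge work to the smaller side of each split.

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:high} presents the algorithm and derives Theorem~\ref{thm:main} from three statements. These concern the distortion, the running time and the construction of covers, and are proved in Sections~\ref{sec:dist}, \ref{sec:time} and \ref{sec:covers} respectively.

\section{Preliminaries}\label{sec:prelim}

We assume that $n\ge2$ and that distances between distinct points lie in $[1,\Delta]$, where $\Delta$ is known. Arithmetic operations have unit cost. Let $R$ be the least power of two with $R\ge\Delta$. The numbers $1,2,4,\dots,R$ are the \emph{levels}, and $L=1+\log_2R$ is their number.

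\paragraph{Best tree fit.}
A weighted tree $T$ whose vertex set contains $X$ is \emph{non-contracting} if $d_T\ge d$ on $X$. Its \emph{distortion} is then $\max_{u\ne v\in X}d_T(u,v)/d(u,v)$, and $\opt$ is the least distortion of such a tree. A tree on $X$ in which every edge $xy$ has length at least $d(x,y)$ is non-contracting, by the triangle inequality. A minimum spanning tree shows that $\opt\le n-1$.

\paragraph{Projections in a tree.}
We regard the edges of a tree with metric $t$ as line segments, and write $[u,v]$ for the path from $u$ to $v$. Let $Z$ be a closed connected subset of the tree, and let $\pi(a)$ be the point of $Z$ nearest to $a$. Then
\begin{equation}\label{eq:proj}
t(a,u)=t(a,\pi(a))+t(\pi(a),u)\qquad\text{for all }u\in Z.
\end{equation}
Moreover, $\pi$ is constant on every connected set disjoint from $Z$.

\paragraph{Working with covers.}
The algorithm accesses the metric through two objects.

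\begin{definition}\label{def:cover}
Let $\gamma\ge1$. A \emph{$(\gamma,\nu)$-cover system} consists of a family $\Cc_r$ of subsets of $X$ for each $r=2^j$, $j\in\mathbb Z$, such that:
\begin{enumerate}
\item[(C1)] every set of $\Cc_r$ has diameter at most $\gamma r$;
\item[(C2)] any two points at distance at most $r$, equal or not, lie in a common set of $\Cc_r$;
\item[(C3)] every point lies in at most $\nu$ sets of $\Cc_r$.
\end{enumerate}
We write $u\sim_r v$ if $u$ and $v$ lie in a common set of $\Cc_r$. A \emph{$\kappa$-estimator} is a procedure that returns values $\dt(u,v)$ with $d\le\dt\le\kappa d$.
\end{definition}

We always take the singletons for $r<1$ and $\Cc_r=\{X\}$ for $r\ge R$. There are thus at most $L+1$ different families. Each point stores the names of the sets that contain it.

\paragraph{The level graph.}
For each level $r$ and each set $B\in\Cc_r$, join one point of $B$ to all the others by edges \emph{of level $r$}. The resulting multigraph $G$ on $X$ is connected. An edge $uv$ of level $r$ has $d(u,v)\le\gamma r$. Charging each edge to the leaf of its star shows that every $K\subseteq X$ spans at most $\nu L|K|$ edges.

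The \emph{score} $\sigma(T)$ of a tree $T$ is the maximum of $d_T(u,v)/r$ over all edges $uv$ of $G$, where $r$ is the level of the edge.

\begin{lemma}\label{lem:score}
A non-contracting tree $T$ has distortion at most $4\sigma(T)$.
\end{lemma}
\begin{proof}
Given $u\neq v$, take the level $r$ with $d(u,v)\le r<2d(u,v)$. By (C2), a path of at most two edges of level $r$ joins $u$ to $v$. Hence $d_T(u,v)\le2r\sigma(T)$.
\end{proof}

\section{High level algorithm}\label{sec:high}

The algorithm receives a guess $c\ge1$ for $\opt$. Let $A$ be the least power of two with
\[
A\ge144(\kappa\gamma c)^2,\qquad\text{and let}\qquad\theta=\gamma c/A .
\]
We maintain a graph $H$, initially equal to $G$, from which edges are only deleted. A recursive call handles a connected component $K$ of $H$, with a \emph{center} $x\in K$ and a \emph{radius} $s>0$. It deletes the edges that are long compared with both the radius and their distance from the center. It then attaches the resulting components to the center. The first call is $\Split(X,x_0,AR)$ for an arbitrary point $x_0$.

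\begin{algorithm}[ht]
\caption{$\Split(K,x,s)$}\label{alg:split}
\lIf{$|K|=1$}{\Return}
\ForEach{level $r$ with $Ar\ge s/2$, and each $u\in K$ with $u\sim_{Ar}x$}{
  delete from $H$ all edges of level $r$ incident to $u$\;
}
\ForEach{connected component $K'$ of $H[K]$}{
  \eIf{$x\in K'$}{
    $\Split(K',x,s/2)$\;
  }{
    $y\gets$ a gate of $K'$\;
    add to $T$ the edge $xy$, with length $\dt(x,y)$\;
    $\Split(K',y,\,s/2+\dt(x,y))$\;
  }
}
\end{algorithm}

It remains to define gates. Consider a call $\Split(K,x,s)$, and let $H_K$ be the graph $H[K]$ at the start of the call, before its deletions. For $u\in K$, let $\rho(u)$ be the least number of the form $2^j$, $j\in\mathbb Z$, with
\[
\rho(u)\ge3\theta\,\bigl(s+\dt(x,u)\bigr).
\]
A point $a$ is \emph{in contact} with a point $y$ under the \emph{first rule} if $a\sim_{\rho(a)}y$, and under the \emph{second rule} if $a\sim_{\rho(y)}y$.

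\begin{definition}\label{def:gate}
Choose one of the two rules, and a walk in $H_K$ that starts at $x$ and reaches $K'$. The walk may stay at a vertex for several steps. Let $a$ be its first vertex that is in contact with some point of $K'$. Any point $y\in K'$ with which $a$ is in contact is a \emph{gate} of $K'$.
\end{definition}

A gate exists because every point is in contact with itself. The choice of rule and walk does not affect the guarantee, and we will use this freedom to save time.

The next lemma holds for every guess $c$, correct or not.

\begin{lemma}\label{lem:inv}
In every call, $K$ is a component of $H$, we have $s\le AR$, and
\begin{equation}\label{eq:inv}
Ar\le s+d(x,u)\quad\text{for every edge of $H_K$ of level $r$ and each of its ends $u$.}
\end{equation}
At most $L$ calls have the same set $K$. Each call builds a non-contracting tree on $K$.
\end{lemma}
\begin{proof}
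The first three claims hold for the first call. Consider an edge of level $r$ that survives the deletions of a call, and one of its ends $u$. Either $Ar<s/2$, or $u\not\sim_{Ar}x$, in which case $d(x,u)>Ar$ by (C2). In both cases
\[
Ar\le s/2+d(x,u)\le s/2+\dt(x,y)+d(y,u)\qquad\text{for every }y.
\]
This gives \eqref{eq:inv} for both kinds of recursive call. The new radius is at most $AR/2+\kappa\Delta\le AR$.

If a call does not disconnect $K$, the next call has the same center and half the radius. Once $s\le2A$, all edges at $x$ are deleted, so $K$ is disconnected. This bounds the number of calls on $K$. Finally, the trees built on the components are joined by one edge for each component that does not contain $x$, and $\dt\ge d$.
\end{proof}

Theorem~\ref{thm:main} rests on the following three statements.

\begin{theorem}\label{thm:dist}
If $c\ge\opt$, then for any choice of gates, Algorithm~\ref{alg:split} returns a tree with $\sigma(T)\le13\kappa\gamma cA=O((\kappa\gamma c)^3)$.
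\end{theorem}

\begin{theorem}\label{thm:time}
For every $c\ge1$, Algorithm~\ref{alg:split} can be run deterministically in time $\Ot(\nu n)$, plus $\Ot(n)$ calls to the estimator.
\end{theorem}

\begin{proposition}\label{prop:covers}
In the four settings of Theorem~\ref{thm:main}, a cover system and an estimator with the following parameters can be built within the time stated there. The construction succeeds with high probability in (i) and (iii), and is deterministic otherwise.
\[
\begin{array}{c|cccc}
 & \gamma & \nu & \kappa & \text{time per estimate}\\ \hline
\text{(i)} & 8/\sqrt\epsilon & \Ot(n^{\epsilon}) & 1 & O(k)\\
\text{(ii)} & 2\sqrt k & 2^k & 1 & O(k)\\
\text{(iii)} & 16/\epsilon & \Ot(n^{\epsilon}) & 32/\epsilon & \Ot(n^\epsilon)\\
\text{(iv)} & 1 & n & 1 & O(1)
\end{array}
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Algorithm~\ref{alg:split} for $c=1,2,4,\dots$, up to the first power of two that is at least $n$. One of these guesses lies in $[\opt,2\opt)$. By Theorem~\ref{thm:dist}, its tree has score $O((\kappa\gamma\opt)^3)$.

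As one more candidate, take a minimum spanning tree of $G$ with respect to levels, and give its edges their lengths under $\dt$. The ends of an edge of $G$ of level $r$ are joined in this tree by fewer than $n$ edges, each of level at most $r$. Its score is therefore at most $\kappa\gamma n$.

The score of a tree is computed with one lowest common ancestor query per edge of $G$. Return the candidate of least score. By Lemma~\ref{lem:score}, its distortion is $O(\min\{(\kappa\gamma\opt)^3,\kappa\gamma n\})$. The constants and running times now follow from Theorem~\ref{thm:time} and Proposition~\ref{prop:covers}.
\end{proof}

\paragraph{High-level overview of the techniques.}
\begin{itemize}
\item \textbf{Theorem~\ref{thm:dist}:} A construction that loses a constant factor at each scale ends with a distortion that depends on $\Delta$. We avoid this by comparing the whole sequence of centers directly with an optimal tree. By \eqref{eq:inv}, the remaining edges are very short compared with $s$ plus their distance from the center. A walk along them therefore cannot enter the part of the optimal tree spanned by $K'$ without making a contact. The error at a gate is a small fraction of the radius plus the progress made in the optimal tree, so the errors do not multiply.
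\item \textbf{Theorem~\ref{thm:time}:} We follow the largest component down the recursion. Its gate is found by searching the other components, which are small. The gates of the small components are postponed until the whole chain of largest components is known. At that point, a single Euler tour provides the walks for all of them.
\end{itemize}

\section{Low Distortion via Gates}\label{sec:dist}

In this section we prove Theorem~\ref{thm:dist}. Assume $c\ge\opt$, and fix a tree $T^*$ whose metric $t$ satisfies $d\le t\le cd$ on $X$. This tree is used only in the analysis. The key statement is that a gate lies almost on the path of $T^*$ from the center to every point of its component.

\begin{proposition}\label{prop:gate}
Let $y$ be a gate of $K'$ in a call $\Split(K,x,s)$. For every $u\in K'$,
\[
t(x,y)+t(y,u)\le t(x,u)+\frac{s+d(x,y)}{6\kappa}.
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:gate}}

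Put $\phi(u)=s+d(x,u)$, and note that $|\phi(u)-\phi(v)|\le d(u,v)$. By \eqref{eq:inv}, every edge $uv$ of $H_K$, of level $r$ say, satisfies
\begin{equation}\label{eq:short}
t(u,v)\le c\gamma r\le\theta\,\phi(u).
\end{equation}
The bound $t(u,v)\le\theta\phi(u)$ also holds trivially when $v=u$.

\begin{lemma}\label{lem:contact}
Let $a,b\in K$.
\begin{enumerate}
\item[(a)] If $d(a,b)\le\theta(\phi(a)+\phi(b))$, then $a$ is in contact with $b$ under both rules.
\item[(b)] If $a$ is in contact with $b$ under either rule, then $t(a,b)\le\phi(b)/(12\kappa)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), let $\mu=\min\{\phi(a),\phi(b)\}$. Then $d(a,b)\le\theta(2\mu+d(a,b))$. Since $\theta\le1/3$, we get $d(a,b)\le3\theta\mu\le\min\{\rho(a),\rho(b)\}$, and (C2) applies.

For (b), note that $\rho(u)\le6\theta\kappa\,\phi(u)$ for all $u$. By (C1) and the choice of $A$,
\[
d(a,b)\le6\gamma\theta\kappa\max\{\phi(a),\phi(b)\}\le\frac{\phi(b)+d(a,b)}{24\kappa c}.
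\]
Hence $d(a,b)\le\phi(b)/(12\kappa c)$, and $t(a,b)\le c\,d(a,b)$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gate}]
Let $Z$ be the union of the paths $[b,b']$ of $T^*$, over all $b,b'\in K'$ that are equal or adjacent in $H_K$. Since $K'$ is connected in $H_K$, the set $Z$ is connected, and it contains $K'$. Let $\pi$ be the projection onto $Z$.

Let $x=a_0,a_1,\dots,a_i=a$ be the walk of Definition~\ref{def:gate}, up to its first contact. We claim that $[a_j,a_{j+1}]$ is disjoint from $Z$ for every $j<i$. Otherwise it meets one of the paths $[b,b']$ that form $Z$, and \eqref{eq:short} gives
\[
d(a_j,b)\le t(a_j,b)\le t(a_j,a_{j+1})+t(b,b')\le\theta(\phi(a_j)+\phi(b)).
\]
By Lemma~\ref{lem:contact}(a), the vertex $a_j$ is then in contact with $b\in K'$. This contradicts the choice of $i$.

So either $a=x$, or $a$ and $x$ lie in a connected set disjoint from $Z$. In both cases they have the same projection $z=\pi(a)=\pi(x)$. By \eqref{eq:proj}, we have $t(z,y)\le t(a,y)$, and $t(x,u)=t(x,z)+t(z,u)$ for $u\in K'$. Therefore
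\[
t(x,y)+t(y,u)\le t(x,z)+2t(z,y)+t(z,u)\le t(x,u)+2t(a,y).
\]
Finally, $2t(a,y)\le\phi(y)/(6\kappa)$ by Lemma~\ref{lem:contact}(b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dist}}

We first bound the distance in $T$ from a center to the points of its cluster. The constant in this bound is the same at every depth of the recursion.

\begin{lemma}\label{lem:depth}
For every call $\Split(K,x,s)$ and every $u\in K$,
\[
d_T(x,u)\le3\kappa\,t(x,u)+s .
\]
\end{lemma}
\begin{proof}
We argue by induction, from the last calls to the first. The claim is trivial if $|K|=1$. Otherwise let $K'$ be the component that contains $u$. If $x\in K'$, the claim follows from the call $\Split(K',x,s/2)$.

If $x\notin K'$, let $y$ be the gate of $K'$. We use the induction hypothesis, then Proposition~\ref{prop:gate} together with $\dt\le\kappa t$ and $d\le t$:
\begin{align*}
d_T(x,u)&\le\dt(x,y)+3\kappa\,t(y,u)+\frac s2+\dt(x,y)\\
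&\le2\kappa\,t(x,y)+\frac s2+3\kappa\bigl(t(x,u)-t(x,y)\bigr)+\frac{s+t(x,y)}2\\
&=3\kappa\,t(x,u)+s-\Bigl(\kappa-\frac12\Bigr)t(x,y).
\end{align*}
Since $\kappa\ge1$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
At the end every component of $H$ is a single point, so every edge of $G$ is deleted. Let $uv$ be an edge of level $r$, deleted in the call $\Split(K,x,s)$ because $u\sim_{Ar}x$. Then $u,v\in K$ and $s\le2Ar$. By (C1),
\[
d(x,u)\le\gamma Ar\qquad\text{and}\qquad d(x,v)\le\gamma Ar+\gamma r\le2\gamma Ar.
\]
Lemma~\ref{lem:depth} and $t\le cd$ now give
\[
d_T(u,v)\le d_T(x,u)+d_T(x,v)\le9\kappa c\gamma Ar+4Ar\le13\kappa\gamma cA\,r.\qedhere
\]
\end{proof}

\section{Finding the Gates in Almost-Linear Time}\label{sec:time}

In this section we prove Theorem~\ref{thm:time}. In each call, we declare one largest component \emph{heavy} and the others \emph{light}. A light component of $K$ has at most $|K|/2$ points.

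A \emph{phase} starts with a call on some set $K_0$ and follows the heavy components
\[
K_0\supseteq K_1\supseteq\dots\supseteq K_q
\]
until a single point remains. We write $x_i$ for the center of the $i$-th call and $H_i$ for the graph $H_{K_i}$ at its start. Calls on disjoint components do not affect each other. We may therefore finish the phase first, and then start a new phase on each of its light components.

\begin{proposition}\label{prop:phase}
A phase, including the gates of all its heavy and light components, can be carried out in time $\Ot(\nu|K_0|)$, plus $\Ot(|K_0|)$ calls to the estimator.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
The starting set of a new phase is at most half as large as that of the phase that created it. Each point therefore belongs to $O(\log n)$ starting sets. Summing Proposition~\ref{prop:phase} over all phases gives the result.
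\end{proof}

It remains to prove Proposition~\ref{prop:phase}. We use the following facts about a phase.
\begin{itemize}
\item By Lemma~\ref{lem:inv}, it has at most $L|K_0|$ calls, so we can spend $\Ot(\nu)$ time on each call.
\item The graph $H_0$ has $\Ot(\nu|K_0|)$ edges. There are also $\Ot(\nu|K_0|)$ incidences between points of $K_0$ and sets of the cover system.
\item Each point of $K_0$ lies in at most one light component of the phase.
\end{itemize}
All data structures below are built from scratch for $K_0$, and only for the sets of the cover system that meet $K_0$.

\subsection{Deleting Edges and Listing Components}

Each point stores its incident edges, grouped by level. For each level $r$ and each $B\in\Cc_{Ar}$, we keep a list $Q_r(B)$, initially equal to $B\cap K_0$. When a point falls into a light component, we remove it from all lists.

In a call with center $x$ and radius $s$, we go through the levels $r$ with $Ar\ge s/2$ and the at most $\nu$ sets $B\in\Cc_{Ar}$ that contain $x$. We empty the list $Q_r(B)$, and delete the edges of level $r$ at each point taken from it. A point of $B\cap K_i$ that is missing from the list has already lost these edges. We thus perform exactly the deletions of Algorithm~\ref{alg:split}. Each list entry and each edge is removed at most once, so the total time is $\Ot(\nu|K_0|)$.

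We store $H[K_0]$ in the structure of Holm, de Lichtenberg and Thorup~\cite{HLT01}, keeping a counter for parallel edges. It supports edge updates in amortized time $O(\log^2n)$, and reports the identity and size of the component of a vertex in time $O(\log n)$. If a call disconnects $K_i$, every new component contains an end of an edge that was just deleted. Querying these ends identifies the heavy component and one point of each light component. We list the light components by graph search, which takes time $\Ot(\nu|K_0|)$ over the whole phase.

\subsection{Gates of Heavy Components}

The gate of the heavy component $K_{i+1}$ is needed at once, because it is the next center. We find it with the first rule.

For every set $B$ of the cover system, we keep a second list $P(B)$ of its points in the current heavy component. After the light points of call $i$ have been removed, $P(B)=B\cap K_{i+1}$.

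Suppose that $x_i\notin K_{i+1}$. We run a breadth-first search from $x_i$ in $H_i$, which includes the edges deleted in this call, and stop when it first reaches $K_{i+1}$. This gives a path from $x_i$ to $K_{i+1}$. For each vertex $a$ of the path in turn, we compute $\rho(a)$ and test whether $P(B)\neq\emptyset$ for some $B\in\Cc_{\rho(a)}$ containing $a$. At the first success, we take any $y\in P(B)$. This is a gate under the first rule.

The search scans only edges incident to light points of this call, and all vertices of the path except the last are light. Each vertex of the path costs $\Ot(\nu)$ time and one estimate. Over the phase, this is within the bounds of Proposition~\ref{prop:phase}.

\subsection{Gates of Light Components}

The search above is too expensive for a light component, because the walk may have to cross the heavy one. We therefore wait until the graphs $H_0\supseteq H_1\supseteq\dots\supseteq H_q$ are all known, and use the second rule.

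\begin{lemma}\label{lem:nested}
In time $\Ot(\nu|K_0|)$ we can compute a spanning tree $F$ of $H_0$ such that $F[K_i]$ is a spanning tree of $H_i$ for every $i$.
\end{lemma}
\begin{proof}
Give each edge $e$ of $H_0$ the weight $\max\{i:e\in H_i\}$. This weight is recorded when $e$ is deleted or falls into a light component. Run Kruskal's algorithm in order of decreasing weight. The edges of weight at least $i$ are exactly those of $H_i$, which is connected. Once they have been processed, the selected edges form a spanning tree of $H_i$. No later edge with both ends in $K_i$ is selected, as it would close a cycle.
\end{proof}

Fix an Euler tour of $F$, that is, a closed walk that traverses every edge once in each direction, and number its $O(|K_0|)$ visits to vertices. Since $F[K_i]$ is a subtree, the tour re-enters $K_i$ at the vertex from which it left. Start the tour at a visit to $x_i$ and omit all visits outside $K_i$. What remains is a walk $W_i$ in $H_i$, possibly with stationary steps, that starts at $x_i$ and reaches every point of $K_i$. We use $W_i$ in Definition~\ref{def:gate}, without ever writing it down.

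We go through the calls $i=0,1,\dots,q-1$ again. For every set $B$ of the cover system, we keep a balanced search tree with the numbers of the visits to points of $B\cap K_i$. Each visit is stored at most $\nu(L+1)$ times. The visits to a point are removed when the point leaves $K_i$. Maintaining these search trees therefore takes time $\Ot(\nu|K_0|)$ in total.

Let $K'$ be a light component of call $i$ with $x_i\notin K'$. For each $y\in K'$, we compute $\rho(y)$ using the center and radius of call $i$. For each $B\in\Cc_{\rho(y)}$ containing $y$, one cyclic successor query gives the first visit of $W_i$ to $B$. Such a visit exists because $y\in B\cap K_i$. Among all these pairs $(y,B)$, we choose one whose visit comes earliest on $W_i$. That visit is the first vertex of $W_i$ in contact with a point of $K'$ under the second rule, so the corresponding $y$ is a gate.

This costs time $\Ot(\nu|K'|)$ and $|K'|$ estimates. The light components of a phase are disjoint, so Proposition~\ref{prop:phase} follows. \qed

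\section{Constructing the Covers}\label{sec:covers}

We prove Proposition~\ref{prop:covers}. It suffices to build $\Cc_r$ for each level $r<R$. In settings (i), (ii) and (iv), the estimator is $d$ itself. In settings (i) and (iii), we add all singletons to each family, and we may assume that $n$ is large.

\paragraph{(i) High-dimensional Euclidean space.}
We use the following theorem of Andoni and Indyk~\cite{AI06}. For every fixed $g>1$ and every $r>0$, there is a random hash function on $\R^k$ that can be sampled and evaluated in time $kn^{o(1)}$. Two points at distance at most $r$ collide with probability at least $n^{-1/g^2-o(1)}$, and two points at distance at least $gr$ collide with probability at most $1/n$.

Take $g=2/\sqrt\epsilon$ and concatenate two independent functions. The two bounds become $p=n^{-\epsilon/2-o(1)}$ and $n^{-2}$. Hash all points of $X$ and choose a representative in each bucket. Keep a bucket only if all its points are within distance $2gr$ of the representative. The kept buckets have diameter at most $4gr=\gamma r$.

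Let $d(u,v)\le r$. With probability at least $p-1/n\ge p/2$, the bucket of $u$ contains $v$ and contains no point at distance $gr$ or more from $u$. Such a bucket is kept. Let $\Cc_r$ consist of the buckets kept in $O(p^{-1}\log(nL))$ independent repetitions. By a union bound, (C2) holds for all pairs and all levels with high probability. We have $\nu=\Ot(n^{\epsilon/2+o(1)})$, and the time is $\Ot(kn^{1+\epsilon/2+o(1)})$.

\paragraph{(ii) Fixed dimension.}
Take the nonempty intersections of $X$ with the cubes $rz+[0,2r)^k$, for $z\in\mathbb Z^k$. Each point lies in $2^k$ cubes, and each cube has diameter $2\sqrt k\,r$. If $d(u,v)\le r$, the cube with $z_j=\lfloor\min\{u_j,v_j\}/r\rfloor$ for all $j$ contains both $u$ and $v$. The sets are found by sorting.

\paragraph{(iii) Weighted graphs.}
We use the partition of Miller, Peng and Xu~\cite{MPX13}. Every vertex $w$ draws an independent exponential variable $\xi_w$ of rate $\beta=\epsilon\ln n/(4r)$. Every vertex $u$ joins the $w$ that maximizes $\xi_w-d(u,w)$. One run of Dijkstra's algorithm computes this partition. If $u$ joins $w$, then $d(u,w)\le\xi_w$.

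We discard the partition if some $\xi_w$ exceeds $8r/\epsilon$, which has probability at most $1/n$. Otherwise every part has diameter at most $16r/\epsilon$.

Fix $u$, and condition on the vertex $w$ that it joins and on all variables other than $\xi_w$. Since the exponential distribution is memoryless, $w$ wins by a margin greater than $2r$ with probability at least $e^{-2\beta r}=n^{-\epsilon/2}$. In that case all vertices within distance $r$ of $u$ also join $w$. Hence $O(n^{\epsilon/2}\log(nL))$ repetitions give (C2) with high probability, in total time $\Ot(mn^{\epsilon/2})$.

For $u\ne v$, let $\dt(u,v)=\gamma r$, where $r$ is the least level with $u\sim_rv$, and let $\dt(u,u)=0$. By (C1) and (C2), we have $d\le\dt\le2\gamma d$. An estimate is computed in time $\Ot(\nu)$ by comparing the sets stored at $u$ and at $v$.

\paragraph{(iv) Distance matrices.}
Let $\Cc_r$ consist of all sets $\{u,v\}$ with $d(u,v)\le r$, including those with $u=v$. Then $\gamma=1$ and $\nu\le n$, and each level takes time $O(n^2)$. \qed

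\end{document}
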